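\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\N{\mathbb N}
\renewcommand\P{\mathbb P}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\im{\operatorname{im}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Ent{\operatorname{Ent}}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cN{\mathcal N}
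\newcommand\cS{\mathcal S}
\newcommand\dd{\mathsf d}
\newcommand\Hu{H^{\mathrm u}}
\newcommand\Hr{H^{\mathrm r}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Stationary measures for arbitrary random walks]{Stationary measures for arbitrary random walks on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a real linear algebraic group, $\Lambda<G$ a discrete subgroup and $\mu$ a compactly supported probability measure on $G$. We prove a structure theorem for the $\mu$-stationary probability measures on $G/\Lambda$ that assumes nothing about the Zariski closure of the acting group or about the Lyapunov exponents. Every ergodic stationary measure is an average of translates of one homogeneous measure. The law of the translate lives on a homogeneous bundle, and it is invariant modulo pairs of points that the walk brings together. Thus contraction is the only obstruction to invariance. The drift arguments of Benoist--Quint and Eskin--Lindenstrauss, which need expansion, are replaced by a comparison in total variation between couplings attached to two nearby futures.
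\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a real Lie group and $\Lambda<G$ a discrete subgroup. A subgroup of $G$ need not preserve any probability measure on a compact invariant subset of $G/\Lambda$, but a random walk on it always has a stationary one. The first question about these measures, going back to Furstenberg, is that of \emph{stiffness}: when is a stationary measure invariant, and what does it look like when it is not?

Benoist--Quint \cite{BQ1,BQ2} answered this when the Zariski closure of the acting group is semisimple without compact factors. Ergodic stationary measures are then invariant and homogeneous, as in Ratner's theorem \cite{Ra} for unipotent flows. Using ideas of Eskin--Mirzakhani \cite{EM}, Eskin--Lindenstrauss \cite{EL} replaced semisimplicity by a dynamical hypothesis: apart from a summand on which the walk is isometric, every vector of the Lie algebra must be expanded. They showed that an ergodic stationary measure then either is invariant or is an average of translates of a non-trivial homogeneous measure. Expansion is also the basis of the work of Simmons--Weiss \cite{SW} and Prohaska--Sert--Shi \cite{PSS}, and of the effective results of B\'enard--He \cite{BH}. The method has been carried over to smooth dynamics, under a non-integrability hypothesis, by Brown--Eskin--Filip--Rodriguez Hertz \cite{BEFR}.

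Without expansion, the results known to us concern particular families of walks. Continuing work of Sargent--Shapira \cite{SS}, Gorodnik--Li--Sert \cite{GLS} studied $\SL_2(\R)$-walks on homogeneous bundles. They treated a case with no expansion in the fibres by a ``six points drift argument'', and pointed to general acting groups as the open challenge. Aggarwal--Ghosh \cite{AG} treated a family of walks on affine lattices. Khalil--Luethi--Weiss \cite{KLW} treated an $S$-arithmetic family that has non-invariant stationary measures. For automorphisms of tori and nilmanifolds, see the recent work of Frisch--Vigdorovich \cite{FV}.

In this article the acting group on $G/\Lambda$ is arbitrary. Its Zariski closure may have any radical, and the walk may have expanding, contracting and neutral directions, with unbounded growth in the neutral ones. We find the mechanism behind every non-invariant stationary measure. Homogeneous bundles of the kind considered in \cite{SS,GLS} appear in the answer.

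\begin{center}$*\quad *\quad *$\end{center}

We fix the following notation. The group $G$ is the group of real points of a linear algebraic group, $\mathfrak g$ is its Lie algebra, $\Lambda<G$ is discrete and $X=G/\Lambda$. Since $\Lambda$ need not be a lattice, this covers all closed groups of real matrices. Let $\mu$ be a compactly supported probability measure on $G$. Let $\Gamma$ be the closed group generated by its support and $H$ the Zariski closure of $\Gamma$ in $G$. We write $a=(a_0,a_1,\ldots)$ for a sequence with law $\P=\mu^{\N}$, called a \emph{future}, $T$ for the shift, and $a^n=a_{n-1}\cdots a_0$. A measure $\nu$ is stationary if $\int g\nu\,d\mu(g)=\nu$. The \emph{contraction group} of $\mu$ is
\[
U_\mu=\{w\in G: a^nw(a^n)^{-1}\to1\text{ in probability}\}.
\]
It is a unipotent group normalized by $H$.

Let $L<G$ be a closed connected subgroup in which $L\cap\Lambda$ is a lattice, and let $M$ be the group generated by the unipotent one-parameter subgroups of $L$. We call the $L$-invariant probability measure $\nu_0$ on $L\Lambda/\Lambda$ a \emph{Ratner measure} if it is $M$-ergodic. The case $L=\{1\}$ is allowed. Let $R$ be the stabilizer of $\nu_0$. A \emph{presentation} of a measure $\nu$ consists of a Ratner measure $\nu_0$ and an ergodic stationary probability measure $\lambda$ on $Y=G/R$ such that
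\[
\nu=\int_Y g\nu_0\,d\lambda(gR).
\]

\begin{theorem}[Dichotomy]\label{thm.dich}
Let $\nu$ be an ergodic stationary probability measure on $X$. At least one of the following holds.
\begin{enumerate}
\item The measure $\nu$ has a presentation with $\dim L>0$.
\item For $\mu$-a.e.\ $g$, we have $g\nu(B)=\nu(B)$ for every $U_\mu$-invariant Borel set $B\subseteq X$.
\end{enumerate}
\end{theorem}

If $U_\mu$ is trivial, as it is under the hypothesis of \cite{EL}, then (2) says that $\nu$ is $\Gamma$-invariant. Our main result also describes the measure $\lambda$ in (1). Let $\mathsf v\in\wedge^{\dim L}\mathfrak g$ be a volume vector of the Lie algebra of $L$, and put
\[
N=\{g\in G:\Ad(g)\mathsf v=\pm\mathsf v\},\qquad Z=G/N.
\]
Then $R<N$, and $Y$ is a homogeneous bundle over $Z$. Its fibre is the quotient of $N/L$ by the discrete group $R/L$. We write $z(y)$ for the base point of $y\in Y$, and $Y_{\cC}$ for the part of $Y$ above a set $\cC\subseteq Z$. For $z=gN$ we put $M_z=gMg^{-1}$, and similarly for other groups and their Lie algebras. The group $M_z$ fixes the fibre above $z$ pointwise.

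\begin{definition}\label{def.sync}
Two points $y,y'\in Y$ are \textbf{synchronized} if $y'=wy$ for some $w\in G$ such that
\[
\dist\big(1,\ a^nwM_{z(y)}(a^n)^{-1}\big)\to0\quad\text{in probability}.
\]
A Borel subset of $Y_{\cC}$ is \textbf{saturated} if it does not separate any two synchronized points of $Y_{\cC}$.
\end{definition}

\begin{theorem}[Structure of stationary measures]\label{thm.main}
Every ergodic stationary probability measure on $X$ has a presentation $(\nu_0,\lambda)$ with the following properties.
\begin{enumerate}
\item The measure $\lambda$ is carried by $Y_{\cC}$ for a closed $H$-orbit $\cC\subseteq Z$.
\item For $\mu$-a.e.\ $g$, we have $g\lambda(B)=\lambda(B)$ for every saturated set $B\subseteq Y_{\cC}$.
\item No other stationary measure on $Y_{\cC}$ agrees with $\lambda$ on the saturated sets.
\end{enumerate}
Any presentation for which $\dim L$ is maximal has these properties.
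\end{theorem}

So a stationary measure is determined by a homogeneous measure together with an \emph{invariant} measure on the synchronization classes of a bundle. Call a vector $v$ in a representation of $G$ \emph{contracted} if $a^nv\to0$ in probability.

\begin{corollary}[Stiffness]\label{cor.stiff}
If the exterior algebra of $\mathfrak g$ contains no non-zero contracted vector, then every stationary probability measure on $X$ is $\Gamma$-invariant.
\end{corollary}

The next examples show why Theorem \ref{thm.main} has the form it does. In both, $\tau_t$ is translation by $t\in\R^2$.

\begin{example}[Reductive groups need not be stiff]
Let $G=\GL_2(\R)\ltimes\R^2$. Let $A_1,A_2$ be contracting matrices that freely generate a discrete subgroup of $\GL_2(\R)$, and let $\mu=\frac12(\delta_{A_1}+\delta_{A_2})$. Take $\Lambda=\langle\tau_{-t_1}A_1,\tau_{-t_2}A_2\rangle$. Then $A_i\tau_v\Lambda=\tau_{A_iv+t_i}\Lambda$. Hence the self-affine measure of the maps $v\mapsto A_iv+t_i$ is stationary. It lives on one $U_\mu$-orbit and is in general not invariant.
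\end{example}

\begin{example}[The contraction need not lie in $H$]\label{ex.torus}
View $\R^2/\Z^2$ inside the space of affine lattices. Let $A\in\SL_2(\Z)$ be hyperbolic. Let $t\neq0$ be an unstable vector that is congruent modulo $\Z^2$ to a stable vector $t'$, and let $\mu=\frac12(\delta_A+\delta_{\tau_tA})$. Let $x$ have any $A$-invariant law, and let the $\epsilon_n$ be independent fair bits, independent of $x$. The law of $x+\sum_{n\geq0}\epsilon_nA^nt'$ is stationary; for $x=0$ this is the classical homoclinic coding of a Bernoulli convolution. Here $U_\mu$ contains the stable line, while $U_\mu\cap H$ is trivial.
\end{example}

\begin{remark}[Scope]
Theorem \ref{thm.main} reduces stationary measures to invariant ones, and does not list the latter. In this generality they include all measures invariant under one diagonal element (compare Example \ref{ex.torus}) or under a higher rank diagonal group. We assume compact support, as in \cite{BQ1,BQ2}, whereas \cite{EL} allows a finite first moment. Finally, the base $Z$ of our bundles embeds in a vector space. We do not treat arbitrary walks on the bundles over flag varieties of \cite{GLS}.
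\end{remark}

\subsection{Ideas of proofs}
As in \cite{BQ2,EL}, we find extra unipotent invariance and use Ratner's theorem to enlarge $L$. The use of two futures comes from \cite{EM,EL}.

\smallskip
\textbullet\ \textbf{Stable couplings.} For each future $a$ we construct a coupling $\rho_a$ of $\nu$ with itself, carried by pairs $(x,wx)$ that are asymptotic under $a$. A form of Ledrappier's invariance principle \cite{Le} shows that these pairs account for all the non-invariance of $\nu$. It remains to show that they are asymptotic under the other futures too.

\smallskip
\textbullet\ \textbf{Unbounded displacements: nearby futures.} Restrict $\rho_a$ to pairs with $w$ in a small cell. Its two marginals have densities in $L^1(\nu)$, and these depend measurably on $a$. So they hardly change, \emph{in total variation}, when $a$ is replaced by a future $a'$ with a long common prefix. Now apply $a^n$. By the coupling $\rho_a$, the two marginals become almost equal. By the coupling $\rho_{a'}$, they differ by the translation $a^nw(a^n)^{-1}$. This gives invariance. We fix the final time $n$ and adjust the branching time, so that no lower bound on the rate of growth is needed.

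\smallskip
\textbullet\ \textbf{Bounded displacements: cross-ratios.} If the displacement neither grows nor decays, we pass to a stationary limit. This step plays the role of the six points argument of \cite{GLS}, where a non-trivial cross-ratio gives invariance under a diagonal group. In our bundles we show that the corresponding cross-ratios equal $1$. It follows that the invariance obtained is always unipotent.

\smallskip
Section \ref{sec.prelim} collects facts on linear actions and bundles. Stable couplings are constructed in Section \ref{sec.couplings}. The theorems are proved in Section \ref{sec.class}.

\section{Preliminaries: Linear actions, bundles and displacements}\label{sec.prelim}

Representations are finite-dimensional and algebraic, and carry Euclidean norms. Linear maps carry the Hilbert--Schmidt norm. We write $\Hu$ for the unipotent radical of $H$. We use freely that orbits of real algebraic groups are locally closed and semialgebraic, that orbit maps are open onto their images, and that orbits of unipotent groups in vector spaces are closed.

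\subsection{Stationary measures on vector spaces}
Let $\eta$ be a finite measure whose support spans a vector space $W$. Considering small balls around a basis chosen in the support, we find $c>0$ such that
\begin{equation}\label{eq.span}
\eta\{v:\|Av\|\geq c\|A\|\}\geq c\quad\text{for every linear map $A$ defined on $W$}.
\end{equation}
Let $V$ be a representation of $G$ and $V^c$ its subspace of contracted vectors. Applying \eqref{eq.span} to the law of $a_0v$, for $v\in V^c$, shows that $V^c$ is $H$-invariant. Let $V_0$ be the span of the supports of all stationary probability measures on $V$. It is also $H$-invariant. Put $V_0^c=V_0\cap V^c$. The first part of the next lemma is essentially due to Bougerol \cite{Bo}; we include a proof.

\begin{lemma}\label{lem.linear}
\textup{(i)} The sequence $\|a^n|_{V_0}\|$ is tight, and the image $K$ of $H$ in $\GL(V_0/V_0^c)$ is compact.

\textup{(ii)} Every ergodic stationary probability measure on $V$ is carried by a closed $H$-orbit. Two points of this orbit that are congruent modulo $V_0^c$ lie in the same $\Hu$-orbit.
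\end{lemma}

\begin{proof}
We may assume $V=V_0$.

(i) Choose a stationary $\eta$ whose support spans $V$. Tightness follows from \eqref{eq.span}. Let $\Gamma^+$ be the closed monoid generated by the support of $\mu$. For a.e.\ $a$ and $\sum_{i\geq0}\mu^{*i}$-a.e.\ $g$, the measures $a_0\cdots a_{n-1}g\eta$ converge to a probability measure that does not depend on $g$; see \cite[\S2.5]{BQbook}. By \eqref{eq.span}, the sequence $a_0\cdots a_{n-1}$ is therefore a.s.\ bounded in $\End(V)$. Each of its limit points $P$ satisfies $Pg\eta=P\eta$ for all $g\in\Gamma^+$. By \eqref{eq.span} again, $P\Gamma^+$ is bounded.

Let $V'\subseteq V''$ be the annihilators of the linear forms with bounded $\Gamma^+$-orbit and with bounded $H$-orbit, respectively. We have shown that $PV'=0$. The monoid $\Gamma^+$ is bounded on $V/V'$. Restricting the image of $\eta$ to a large bounded $\Gamma^+$-invariant set gives a stationary measure on $V/V'$ with a finite, positive definite second moment matrix $Q$. The same argument applied to this measure gives
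\[
Pg\,Q\,(Pg)^t=PQP^t\quad\text{on }V/V'
\]
for $g\in\Gamma^+$. This is a polynomial identity, so it holds for all $g\in H$. Hence $PH$ is bounded on $V/V'$, and $PV''\subseteq V'$. A product of two limit points thus vanishes on $V''$. Cutting $a^n$ into two independent halves, we get $V''\subseteq V^c$. As $H$ is bounded on $V/V''$, (i) follows.

(ii) Write $H=\Hr\ltimes\Hu$ with $\Hr$ reductive, and let $V^\flat$ be an $\Hr$-invariant complement of $V^c$. The group $\Hu$ acts trivially on $V/V^c$. An ergodic $\eta$ projects to a single $K$-orbit in $V/V^c$, which is the bijective image of a compact orbit $\Hr v^\flat\subseteq V^\flat$. Choose a compact set $C\subseteq\Hr$ with $Cv^\flat=\Hr v^\flat$. Then $Hv^\flat=C\Hu v^\flat$ is closed. Almost every $v$ differs from a point of this orbit by a contracted vector. So $\dist(a^nv,Hv^\flat)\to0$ in probability, and $\eta(Hv^\flat)=1$ by stationarity. The last assertion follows from $Hv^\flat=\Hu\Hr v^\flat$.
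\end{proof}

\subsection{Displacements}\label{sub.disp}
Fix a presentation $(\nu_0,\lambda)$. Since $R$ preserves $L\Lambda/\Lambda$, we have $R=L\Lambda_1$ with $\Lambda_1=R\cap\Lambda$. Conjugation by $\Lambda_1$ preserves $L$ and its lattice, hence its Haar measure. Thus $R<N$. A Lie algebra generated by nilpotent elements is algebraic, so $M$ has finite index in its Zariski closure $\overline M$. Both groups are normal in $N$. A nilpotent element of $\mathfrak n/\mathfrak m$ lifts to a nilpotent element of $\mathfrak n$. By the definition of $M$, it follows that
\begin{equation}\label{eq.nilp}
\mathfrak l/\mathfrak m\text{ contains no non-zero nilpotent element of }\mathfrak n/\mathfrak m .
\end{equation}

A \emph{displacement} is a pair $\dd=(z,wM_z)$ with $z\in Z$ and $w\in G$; we abbreviate it to $(z,w)$. It sends a point $y$ above $z$ to $\dd y:=wy$. It is \emph{trivial} if $w\in M_z$. The displacements form a manifold $\cD$, on which $G$ acts by $g(z,w)=(gz,gwg^{-1})$. We now linearize this action.

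\begin{lemma}\label{lem.Xi}
There are complex representations $E$ and $V$ of $G$ with the following properties. The pointwise stabilizer of the space $E_z$ of $M_z$-fixed vectors in $E$ is $\overline M_z$. The bundle $\{(z,A):z\in Z,\ A\in\Hom(E_z,E)\}$ has a $G$-equivariant semialgebraic embedding $\Xi$ into $V$, which is affine in $A$.
\end{lemma}

\begin{proof}
The group $\overline M$ has no non-trivial algebraic character. By Chevalley's theorem it is the stabilizer of a vector in some representation $E$. This gives the first property.

The complex Zariski closure of $N$ has finite index in the stabilizer of the vector $\mathsf v\otimes\mathsf v$. Such a subgroup is observable: each of its representations embeds in a representation of the ambient group \cite{BHM}, \cite[\S2]{Gr}. So the dual of $E^M$ embeds $N$-equivariantly in a representation $E'$ of $G$. Let $q\in E^M\otimes(E^M)^*\subseteq E\otimes E'$ be the identity tensor, which is fixed by $N$. Set
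\[
\Xi(gN,A)=\big(g(\mathsf v\otimes\mathsf v),\ (A\otimes1)gq\big).
\]
The first coordinate embeds $Z$, and the second is linear and injective in $A$.
\end{proof}

From now on, $V$ is this representation regarded as a real vector space, and $V_0$, $V^c$, $K$ refer to it. We regard $\mathfrak n_z/\mathfrak m_z$ as a subalgebra of $\End(E_z)$. For $\dd=(z,w)$ we write
\[
\Xi(\dd)=\Xi(z,w|_{E_z}),\qquad\Delta(\dd)=\Xi(\dd)-\Xi(z,1).
\]
Both maps are equivariant. Apply Lemma \ref{lem.linear} to the image of $\lambda$ under $y\mapsto\Xi(z(y),1)$. It shows that $\lambda$ is carried by $Y_{\cC}$ for an $H$-orbit $\cC\subseteq Z$ such that $\Xi(\cC,1)$ is closed in $V_0$. In particular $\cC$ is closed, and the sets
\[
\cC_k=\{z\in\cC:\|\Xi(z,1)\|\leq k^2\}
\]
are compact.

The map $\Xi:\cD\to\Xi(\cD)$ is a finite covering, since it only sees $w$ modulo $\overline M_z$. We use paths to keep track of the sheets. For a subspace $W\subseteq V$, let $\cD(W)$ be the set of displacements $\dd$ based in $\cC$ with $\Delta(\dd)\in W$. Let $\cD^\circ(W)$ be the set of points joined to a trivial displacement by a path in $\cD(W)$. Being a finite cover of a semialgebraic set, $\cD(W)$ is locally path connected. So $\cD^\circ(W)$ is open and closed in it. Moreover $h\cD^\circ(W)=\cD^\circ(hW)$ for $h\in H$. Let $\cD^\circ_k(W)$ be the subset for which the path can be chosen with $\|\Xi(z,1)\|\leq k$ and $\|\Delta\|\leq k$ throughout. These conditions are analytic in $(W,\dd)$, hence universally measurable.

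\begin{lemma}\label{lem.small}
For every $k$ and every neighbourhood $\cN$ of the set of trivial displacements, there is $\eps>0$ with the following property. If $\dd\in\cD_k^\circ(W)$ and $h\in H$ satisfy $\|h|_{V_0}\|\leq k$ and $\|h|_W\|\leq\eps$, then $h\dd$ lies in $\cN$ and is based in $\cC_k$.

In particular, if $\dd\in\cD^\circ(V^c)$ is based at $z(y)$, then $y$ and $\dd y$ are synchronized.
\end{lemma}

\begin{proof}
The image under $h$ of a path defining $\dd$ is based in $\cC_k$, and satisfies $\|\Delta\|\leq k\eps$. The map $w\mapsto w|_{E_z}$ embeds $G/\overline M_z$. So, uniformly over $\cC_k$, a displacement with small $\Delta$ is close to one of the finitely many points of $\overline M_z/M_z$. The path starts at the trivial one, and so stays close to it. For the last assertion take $h=a^n$ and use Lemma \ref{lem.linear}(i).
\end{proof}

\subsection{Balanced displacements}
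Let $z\in\cC$. We call an idempotent $\pi\in\End(E_z)$ \emph{recurrent} if $\Xi(z,\pi)$ lies in $V_0$ and has a closed $H$-orbit. We call a displacement $(z,w)$ \emph{balanced} if $z\in\cC$, $wz\in\Hu z$, and
\[
F_\pi(r,w):=\det\big(\pi r^{-1}w|_{\im\pi}\big)=1
\]
for every recurrent $\pi\in\End(E_z)$ and every $r\in\Hu$ with $rz=wz$. These determinants are the cross-ratios mentioned in the introduction.

\begin{lemma}\label{lem.balanced}
\textup{(i)} The balanced displacements form a closed $H$-invariant set.

\textup{(ii)} For a.e.\ $a$, every displacement $(z,w)$ with $z,wz\in\cC$ and $a^nw(a^n)^{-1}\to1$ is balanced.
\end{lemma}

\begin{proof}
(i) Invariance is clear. Suppose that the $(z_j,w_j)$ are balanced and converge to $(z,w)$. Translating by elements of $H$ that tend to $1$, we may assume $z_j=z$. Since $\Hu z$ is closed, it contains $wz$. If $rz=wz$, then $w_jz=r_jz$ for some $r_j\to r$ in $\Hu$. So $F_\pi(r,w)=\lim F_\pi(r_j,w_j)=1$.

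(ii) For a.e.\ $a$ there is a subsequence along which $\|a^n|_{V_0}\|$ is bounded and $\|a^n|_{V_0^c}\|\to0$. We work along it. We have
\[
a^n\big(\Xi(wz,1)-\Xi(z,1)\big)=\big(a^nw(a^n)^{-1}-1\big)a^n\Xi(z,1)\to0 .
\]
By Lemma \ref{lem.linear}, the vector $\Xi(wz,1)-\Xi(z,1)$ lies in $V_0^c$, and $wz\in\Hu z$.

Fix $\pi$ and $r$, and put $p=\Xi(z,\pi)$. The sequence $a^np$ is bounded in the closed orbit $Hp$. So $a^n=h_ns_n$, with $h_n\in H$ bounded and $s_n\in H$ fixing $p$. Then $s_nws_n^{-1}\to1$. Also $s_nrs_n^{-1}p=s_nrp\to p$, because $rp-p\in V_0^c$. Hence $s_nrs_n^{-1}=r_nr_n'$, where $r_n\to1$ in $\Hu$ and $r_n'\in\Hu$ fixes $p$. Elements that fix $p$ preserve $E_z$ and commute with $\pi$, and $r_n'$ is unipotent. Therefore
\[
F_\pi(r,w)=F_\pi(s_nrs_n^{-1},s_nws_n^{-1})=F_\pi(r_n,s_nws_n^{-1})\to1.\qedhere
\]
\end{proof}

\section{Stable couplings}\label{sec.couplings}

In this section $G$ may be any closed group of real matrices. It acts on $X\times G$ by $g(x,w)=(gx,gwg^{-1})$. We write $ga$ for the future $(g,a_0,a_1,\ldots)$.

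\subsection{An invariance principle}

\begin{proposition}\label{prop.coupling}
Let $\nu$ be an ergodic stationary probability measure on $X$. There is a measurable family $(\rho_a)$ of probability measures on $X\times G$ with the following properties.
\begin{enumerate}
\item For a.e.\ $a$, under $\rho_a$ both $x$ and $wx$ have law $\nu$, and $a^nw(a^n)^{-1}\to1$ almost surely.
\item For a.e.\ $a$, we have $\int g\rho_{ga}\,d\mu(g)\leq2\rho_a$.
\item Let $\mathcal R\subseteq X\times G$ be a $\Gamma$-invariant Borel set with $\rho_a(\mathcal R)=1$ for a.e.\ $a$. Then for $\mu$-a.e.\ $g$, we have $g\nu(B)=\nu(B)$ for every Borel set $B$ such that $1_B(x)=1_B(wx)$ for all $(x,w)\in\mathcal R$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Observing the walk.} We use a partition in the style of Ma\~n\'e \cite{Ma}, with a random mesh. Fix a compact set $C\subseteq X$ of positive measure. Fix $\delta>0$ such that $w\mapsto wx$ is injective on $\{\|w-1\|\leq\delta\}$ for all $x\in C$. Let $D\geq2$ be a Lipschitz constant for conjugation by every element of the support of $\mu$. For $j\geq1$, partition $C$ into $e^{O(j)}$ Borel cells so that two points of a cell differ by some $w$ with $\|w-1\|\leq\delta D^{-j}$.

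Let the $\theta_n$ be i.i.d., equal to $j\geq1$ with probability $2^{-j}$, and let $x_0$ have law $\nu$. We take $x_0$, $a$ and $\theta$ independent, and put $\omega_n=(a_n,\theta_n)$ and $x_n=a^nx_0$. The process $(\omega_n,x_n)$ is stationary and ergodic \cite[Chapter 2]{BQbook}.

If $x_n\notin C$, let $O_n$ be a blank symbol. If $x_n\in C$, let $t_n\geq1$ be the time until the next visit to $C$. In this case $O_n$ records $j=t_n+\theta_n$ and the cell of $x_n$ in the $j$-th partition. By Kac's lemma $j$ is integrable, so $O_n$ has finite entropy. Let $\cS_n$ be the $\sigma$-algebra generated by $(\omega_i,O_i)_{i\geq n}$.

\textbf{The coupling.} Let $x_0'$ be a copy of $x_0$ that is conditionally independent of it given $\cS_0$. The two points produce the same observations. At each visit $n$ to $C$, we thus have $a^nx_0'=w_nx_n$ with $\|w_n-1\|\leq\delta D^{-t_n-\theta_n}$. The conjugates of $w_n$ along the walk stay within $\delta$ of $1$ up to the next visit. At that visit the conjugate equals $w_{n+t_n}$, by injectivity. So $x_0'=wx_0$ for an element $w$ whose conjugates $a^nw(a^n)^{-1}$ are bounded, and equal $w_n$ at the visits.

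Consider the space of matrices whose conjugates by the $a^i$ are bounded. Let $\beta(a)<\infty$ be the supremum of the norms of these conjugations on it. At each visit $n$,
\[
\sup_{i\geq n}\|a^iw(a^i)^{-1}-1\|\leq\beta(T^na)\,\delta D^{-\theta_n}.
\]
By ergodicity, the infimum of the right-hand side over the visits is a.s.\ $0$. Hence the conditional law $\rho_a^0$ of $(x_0,w)$ given $a$ satisfies (1). So do the families defined by $\rho_a^{i+1}=\int g\rho^i_{ga}\,d\mu(g)$. Then $\rho_a=\sum_{i\geq0}2^{-i-1}\rho^i_a$ satisfies (1) and (2).

\textbf{An entropy estimate.} We write $\Ent$ for Shannon entropy and $I$ for mutual information. The sequence $A_n=\Ent(O_{[0,n)}\mid\omega)$ is finite and subadditive. Let $\alpha=\lim A_n/n$. By stationarity and the chain rule,
\[
I(\omega_{[0,n)};O_{[n,n+m)}\mid\omega_{\geq n})=A_m-\Ent(O_{[n,n+m)}\mid\omega)\leq A_m+A_n-A_{n+m}.
\]
As $m\to\infty$, the left-hand side increases to $I(\omega_{[0,n)};\cS_n)$. Also $\limsup_m(A_{n+m}-A_m)\geq n\alpha$. Therefore
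\[
I(a_{[0,n)};\cS_n)\leq A_n-n\alpha=o(n).
\]
Put $I_n=I(a_0;\,a_{[1,n)},\cS_n)$. Since the letters are independent, the chain rule gives $I(a_{[0,n)};\cS_n)=I_1+\cdots+I_n$. Hence $\liminf I_n=0$.

\textbf{Proof of (3).} Using independent randomness, draw $x_n^*$ from the conditional law of $x_n$ given $\cS_n$. By stationarity, $x_n^*=wx_n$ for some $w$ with $(x_n,w)\in\mathcal R$, almost surely. Put $x^*=(a_{n-1}\cdots a_1)^{-1}x_n^*$. Since $\mathcal R$ is invariant, almost surely $1_B(x^*)=1_B(x_1)$ for all the sets $B$ in (3) at once. The law of $x_1$ is $\nu$, and its law given $a_0=g$ is $g\nu$. Finally $I(a_0;x^*)\leq I_n$. By Pinsker's inequality, $\sup_B|g\nu(B)-\nu(B)|$ is bounded for a.e.\ $g$ by a function of $g$ whose $\mu$-integral is at most $\sqrt{I_n/2}$. This proves (3).
\end{proof}

\subsection{Nearby futures}
To \emph{branch $a$ at time $\ell$} is to keep $a_0,\ldots,a_{\ell-1}$ and replace the other letters by new independent ones. We allow $\ell$ to depend on the whole of $a$. The law of the resulting future $a'$ is absolutely continuous with respect to $\P$, as one sees by summing over the values of $\ell$.

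\begin{lemma}\label{lem.near}
Let $\ell_j(a)$ be measurable times with $\inf_a\ell_j(a)\to\infty$, and let $a'$ be obtained by branching $a$ at time $\ell_j(a)$. For every measurable map $f$ into a separable metric space, $\dist(f(a),f(a'))\to0$ in probability as $j\to\infty$.
\end{lemma}

\begin{proof}
We may assume that the metric is bounded. Given $\eps>0$, choose $f_0$ depending on finitely many letters such that $e=\dist(f,f_0)$ has mean at most $\eps^2$. For large $j$ we have $f_0(a)=f_0(a')$, so $\dist(f(a),f(a'))\leq e(a)+e(a')$. The conditional mean of $e(a')$ given $a$ is at most $\sup_\ell\mathbb E[e\mid a_0,\ldots,a_{\ell-1}]$. By Doob's inequality, this exceeds $\eps$ with probability at most $\eps$.
\end{proof}

\section{Arbitrary Zariski closure: structure of stationary measures}\label{sec.class}

The theorems will follow from the next statement.

\begin{proposition}\label{prop.step}
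Let $(\nu_0,\lambda)$ be a presentation of an ergodic stationary probability measure $\nu$. Either it satisfies Theorem \ref{thm.main}\textup{(2)}, or $\nu$ has a presentation with larger $\dim L$.
\end{proposition}

\subsection{The setting and the cases}
We keep the notation of \S\ref{sub.disp}. The group $H$ acts on $K$ by left translation. Let $\widehat X=G/\Lambda_1\times K$, a quotient of $G\times K$ by a discrete group. The fibres of $G/\Lambda_1\to Y$ carry equivariant probability measures, copies of $\nu_0$. Together with the Haar measure of $K$, they lift $\lambda$ to a stationary measure on $\widehat X$. Choose an ergodic component $\hat\nu$ of the lift that projects to $\lambda$. Let $\hat\lambda$ be its image on $\widehat Y=Y\times K$.

Apply Proposition \ref{prop.coupling} to $\hat\nu$. Conjugation in $K$ is isometric, so the $K$-component of $w$ is a.s.\ trivial. A pair $(x,w)$ determines a point $\hat y=(y,\kappa)\in\widehat Y$ and a displacement $\dd=(z(y),w)$, and we also write $\rho_a$ for the law of $(\hat y,\dd)$. Both $\hat y$ and $\dd\hat y=(\dd y,\kappa)$ have law $\hat\lambda$.

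Let $W(a)\subseteq V$ be the span of the support of the law of $\Delta(\dd)$ under $\rho_a$. Let $V_1$ be the smallest subspace that contains $W(a)$ for a.e.\ $a$.

\begin{lemma}\label{lem.W}
Almost surely $a_0W(a)=W(Ta)$, and $V_1$ is $H$-invariant. We have $\|a^n|_{W(a)}\|\to0$ in probability. For a.e.\ $a$, $\rho_a$-a.e.\ displacement is balanced and lies in $\cD^\circ(W(a))$.
\end{lemma}

\begin{proof}
Proposition \ref{prop.coupling}(2) gives $a_0W(a)\subseteq W(Ta)$. The two dimensions have the same law, so equality holds. It follows that $V_1$ is invariant.

The base point of $a^n\dd=(a^nz,a^nw(a^n)^{-1})$ has a fixed law, and its second coordinate tends to $1$. So $a^n\Delta(\dd)=\Delta(a^n\dd)\to0$ in probability. By \eqref{eq.span}, $\|a^n|_{W(a)}\|\to0$ in probability.

The displacement $\dd$ is balanced by Lemma \ref{lem.balanced}. For each $z\in\cC$ and each $W$, every $(z,w)\in\cD(W)$ with $w$ close enough to $1$ lies in $\cD^\circ(W)$. The law of $(a^nz,W(T^na))$ does not depend on $n$. Hence the probability that $a^n\dd\in\cD^\circ(W(T^na))$ tends to $1$. It equals the probability that $\dd\in\cD^\circ(W(a))$.
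\end{proof}

There are three possibilities.

\smallskip
\noindent\textbullet\ \textit{Case 1}: Contracted displacements. We have $V_1\subseteq V^c$.

\noindent\textbullet\ \textit{Case 2}: Unbounded displacements. The sequence $\|a^n|_{V_1}\|$ is not tight.

\noindent\textbullet\ \textit{Case 3}: Bounded displacements. It is tight, and $V_1\not\subseteq V^c$.

\subsection{Case 1: Contracted displacements}
Let $\mathcal R$ be the set of pairs $(x,w)\in\widehat X\times G$ whose displacement $(z,w)$ lies in $\cD^\circ(V^c)$ and satisfies $wz\in\cC$. It is a closed invariant set. By Lemma \ref{lem.W} it has full $\rho_a$-measure. By Lemma \ref{lem.small}, it only relates points whose images in $Y_{\cC}$ are synchronized. So Proposition \ref{prop.coupling}(3) gives Theorem \ref{thm.main}(2).

\subsection{Drift measures}
In the other two cases we enlarge $L$. A \emph{drift measure} is a finite measure $m$ on $Y\times\cD$ with the following properties:
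\begin{itemize}
\item its first marginal is at most $\lambda$;
\item for $m$-a.e.\ $(y,\dd)$, the displacement $\dd=(z,w)$ is non-trivial and balanced, and $wz=z=z(y)$;
\item it is invariant under $(y,\dd)\mapsto(\dd y,\dd)$.
\end{itemize}

\begin{proposition}\label{prop.drift}
In Cases 2 and 3 there are $k\in\N$ and $c_0>0$ with the following property. For every neighbourhood $\cN$ of the set of trivial displacements, there is a drift measure of mass at least $c_0/4k$, carried by displacements in $\cN$ that are based in $\cC_k$.
\end{proposition}

We begin with preparations common to both cases.

\textbf{Generic position of $W(a)$.} By ergodicity of the shift, $p=\dim W(a)\geq1$ is a.s.\ constant. Let $\xi(a)\in\wedge^pV$ be a unit volume vector of $W(a)$. Let $\Pi$ be the smallest subspace that contains $\xi(a)$ almost surely.

\begin{lemma}\label{lem.generic}
There is $c>0$ such that $\P(\|S\xi(a)\|\geq c\|S\|)\geq3/4$ for every linear map $S$ from $\Pi$ to a Euclidean space.
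\end{lemma}

\begin{proof}
By compactness, it suffices to show that proper subspaces of $\Pi$ are null for the law $\zeta$ of $\xi(a)$. Consider the subspaces of positive measure and least dimension. Two of them meet in a null set, so one of them, $\Pi'$, has maximal measure. By Lemma \ref{lem.W},
\[
\P(\xi(a)\in\Pi'\mid a_0,\ldots,a_{n-1})=\zeta(a^n\Pi')\leq\zeta(\Pi').
\]
The left-hand side tends to $1$ with positive probability. So $\zeta(\Pi')=1$ and $\Pi'=\Pi$.
\end{proof}

For $h\in H$, define a linear map $S_h:\wedge^pV\to V\otimes\wedge^{p-1}V$ by
\[
S_h(e_1\wedge\cdots\wedge e_p)=\sum_i(-1)^{i-1}he_i\otimes(e_1\wedge\cdots\widehat{e_i}\cdots\wedge e_p).
\]
If $\xi$ is a volume vector of a $p$-dimensional subspace $W$, then $\|h|_W\|=\|S_h\xi\|/\|\xi\|$. As $V_1$ is a finite sum of spaces $W(a)$, there is $c'>0$ such that
\begin{equation}\label{eq.V1}
\|S_h|_\Pi\|\geq c'\|h|_{V_1}\|\qquad(h\in H).
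\end{equation}

\textbf{Choosing parameters and sets.} Let $\rho_{a,k}$ be the restriction of $\rho_a$ to $\{\dd\in\cD_k^\circ(W(a))\}$. Let $\Omega_k$ be the set of futures $a$ such that
\begin{equation}\label{eq.Omega}
\rho_{a,k}\{\|A\Delta(\dd)\|\geq\|A\|/k\}\geq1/k\quad\text{for all linear }A:W(a)\to V.
\end{equation}
By Lemma \ref{lem.W} and \eqref{eq.span}, $\P(\Omega_k)\to1$. Each of the two cases will provide a constant $c_0>0$. We then fix $k$ such that
\begin{equation}\label{eq.k}
\P(a\notin\Omega_k)+\sup_n\P(\|a^n|_{V_0}\|>k)\leq c_0/10 .
\end{equation}
Let $\cN$ be given, and let $\cN_k$ be its part based in $\cC_k$. Shrinking $\cN$, we may assume that $\cN_k$ is compact and that $\Xi$ is injective on it. We may also assume that each $(z,w)\in\cN_k$ with $wz=z$ equals $(z,\exp v)$ for some $v\in\mathfrak n_z/\mathfrak m_z$ with $\|v\|<1$. Let $\eps$ be given by Lemma \ref{lem.small}.

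\subsection{Case 2: Unbounded displacements}
There are $c_0>0$ and $n_j\to\infty$ such that $\P(\|a^{n_j}|_{V_1}\|>j)\geq c_0$. We write $n=n_j$.

\textbf{Choosing the branching time.} For $0\leq\ell\leq n$, put
\[
s_\ell(a)=\frac{\|S_{a^n}(a^\ell)^{-1}|_\Pi\|}{\|(a^\ell)^{-1}|_\Pi\|}.
\]
Suppose $a'$ is obtained by branching $a$ at time $\ell$. Then $W(a')=(a^\ell)^{-1}W(T^\ell a')$, and $T^\ell a'$ is independent of $a$. Apply Lemma \ref{lem.generic} to the numerator and to the denominator. Given $a$, with probability at least $1/2$ we get
\begin{equation}\label{eq.scale}
c\,s_\ell(a)\leq\|a^n|_{W(a')}\|\leq c^{-1}s_\ell(a).
\end{equation}
For $\ell=n$, the future $a'$ has law $\P$ and $a'^n=a^n$. So \eqref{eq.scale} and Lemma \ref{lem.W} show that $s_n\to0$ in probability. By \eqref{eq.V1}, we have $s_0>c'j$ with probability at least $c_0$. Since $\Pi$ is invariant and $\mu$ has compact support, there is a constant $D>1$ such that $D^{-1}\leq s_{\ell+1}/s_\ell\leq D$.

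On the event $\{s_0>c'j,\ s_n<c\eps\}$, let $\ell(a)$ be the first index with $s_\ell<c\eps$. Off this event, put $\ell(a)=n$. Then $\inf\ell\to\infty$ as $j\to\infty$. For large $j$ we have $s_{\ell(a)}\geq c\eps/D$ on the event. From now on, $a'$ is obtained by branching $a$ at time $\ell(a)$. Let $\mathcal G_j$ be the event
\[
c^2\eps/D\leq\|a^n|_{W(a')}\|\leq\eps,\qquad\|a^n|_{V_0}\|\leq k,\qquad a'\in\Omega_k .
\]
By \eqref{eq.scale}, \eqref{eq.k} and Lemma \ref{lem.near} applied to $1_{\Omega_k}$, it has probability at least $c_0/4$ for large $j$.

Let $m_j$ be the image on $Y\times\cD$ of the measure $\mathbb E[1_{\mathcal G_j}\,a^n\rho_{a',k}]$. Its first marginal is at most $\mathbb E[a^n\lambda]=\lambda$; here we use that $n$ is not random. By Lemma \ref{lem.small}, $m_j$ is carried by $Y\times\cN_k$. By \eqref{eq.Omega}, it gives mass at least $c_0/4k$ to the closed set $\{\|\Delta\|\geq c^2\eps/Dk\}$. Passing to a subsequence, $m_j$ converges weakly to a measure $m$ with the same three properties. By Lemma \ref{lem.balanced}(i), $m$-a.e.\ displacement is balanced.

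\textbf{Drift argument.} We claim that $m$ is invariant under $(y,\dd)\mapsto(\dd y,\dd)$. Let $\phi\in C_c(Y)$ and $\psi\in C_c(V)$, and put
\[
\Phi_j(y,\dd)=\phi(a^ny)-\phi\big(a^n(\dd y)\big).
\]
As $\Xi$ is injective on $\cN_k$, it suffices to prove that
\begin{equation}\label{eq.drift}
\mathbb E\Big[1_{\mathcal G_j}\int\psi(a^n\Xi(\dd))\,\Phi_j\,d\rho_{a',k}\Big]\to0 .
\end{equation}
We have $a^n\Xi(\dd)=a^n\Xi(z,1)+a^n\Delta(\dd)$. On $\mathcal G_j$ this is a uniformly Lipschitz function of the pair $(\Xi(z,1),\Delta(\dd))\in V_0\times W(a')$, which ranges in a fixed bounded subset of $V\times V$. Partition that subset into finitely many small Borel cells, independent of $j$, $a$ and $a'$. On each cell $\psi(a^n\Xi(\dd))$ is constant, up to an error as small as we wish. So \eqref{eq.drift} follows once we show, for each cell $Q$, that $\int_Q\Phi_j\,d\rho_{a',k}\to0$ in probability.

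The images of $\rho_{a,k}|_Q$ under the maps $(\hat y,\dd)\mapsto y$ and $(\hat y,\dd)\mapsto\dd y$ are both at most $\lambda$. Let $f_a\in L^1(\lambda)$ be the difference of their densities. The map $a\mapsto f_a$ is weakly measurable, hence measurable, since $L^1(\lambda)$ is separable. For $b\in\{a,a'\}$ we have
\[
\int_Q\Phi_j\,d\rho_{b,k}=\int\phi(a^ny)f_b(y)\,d\lambda(y).
\]
Therefore
\[
\Big|\int_Q\Phi_j\,d\rho_{a',k}\Big|\leq\|\phi\|_\infty\|f_{a'}-f_a\|_{L^1(\lambda)}+\int|\Phi_j|\,d\rho_a .
\]
The first term tends to $0$ in probability by Lemma \ref{lem.near}. The second tends to $0$ by Proposition \ref{prop.coupling}(1) and the uniform continuity of $\phi$. This proves the claim.

For $m$-a.e.\ $(y,\dd)$, the displacement $\dd=(z,w)$ is based at $z(y)$. By the claim it is also based at $z(\dd y)$, so $wz=z$. The restriction of $m$ to non-trivial displacements is the drift measure required in Proposition \ref{prop.drift}.

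\subsection{Case 3: Bounded displacements}
If $\|a^n|_{V_1}\|$ tended to $0$ in probability along a subsequence, tightness and submultiplicativity would give $V_1\subseteq V^c$. So there is $c_0>0$ such that $\P(\|a^n|_{V_1}\|\geq c_0)\geq c_0$ for all $n$.

\textbf{A stationary limit.} Let $b$ be a future independent of $a$, and put $h=b^na^\ell$. We have $\|h|_{W(a)}\|\leq\|b^n|_{V_1}\|\,\|a^\ell|_{W(a)}\|$. By tightness and Lemma \ref{lem.W}, we can fix $\ell$ so that, for all $n$, this is at most $\eps$ with probability at least $1-c_0/10$. On the other hand, Lemma \ref{lem.generic} and \eqref{eq.V1} give $\|b^n|_{W(T^\ell a)}\|\geq cc'c_0$ with probability at least $3c_0/4$. On this event $\|h|_{W(a)}\|\geq\eps'$, for some $\eps'>0$ independent of $n$.

Put $m_0=\mathbb E[a^\ell\rho_a]$, a probability measure on $\widehat Y\times\cD$. By \eqref{eq.Omega}, \eqref{eq.k} and Lemma \ref{lem.small}, each $\mu^{*n}*m_0$ gives mass at least $c_0/2k$ to displacements in the compact set
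\[
\cN_k'=\{\dd\in\cN_k:\|\Delta(\dd)\|\geq\eps'/k\}.
\]
Let $m$ be a vague limit point of the Ces\`aro averages of $\mu^{*n}*m_0$. It is a finite stationary measure, and its images under $\hat y$ and $\dd\hat y$ are at most $\hat\lambda$. As the first marginals of the averages all equal $\hat\lambda$, we have $m(\widehat Y\times\cN_k')\geq c_0/2k$.

Almost every displacement is balanced, so $\Xi(wz,1)-\Xi(z,1)\in V_0^c$. A stationary measure on $V_0^c$ is concentrated at $0$. Hence $wz=z$ almost everywhere.

\textbf{Invariance.} Restrict $m$ to the displacements $(z,\exp v)$ for which $v\in\mathfrak n_z/\mathfrak m_z$ has spectral radius less than $1$. This is an invariant Borel set on which $\Xi$ is injective, and it contains almost all of $\cN_k'$. Let $m'$ be a typical ergodic component of the restriction. Let $m'_1$ and $m'_2$ be its images under
\[
(\hat y,\dd)\mapsto(\hat y,\Xi(\dd))\qquad\text{and}\qquad(\hat y,\dd)\mapsto(\dd\hat y,\Xi(\dd)).
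\]
They are stationary measures on $\widehat Y\times V_0$. Both project to $\hat\lambda$, because $\hat\lambda$ is ergodic.

The function $\kappa^{-1}(\Xi(\dd)+V_0^c)$ is $H$-invariant, so it is $m'$-a.e.\ constant. The points $\hat y$ and $\dd\hat y$ have the same coordinate $\kappa$. Thus, if we couple $m'_1$ and $m'_2$ over $\hat\lambda$, their $V_0$-coordinates differ by a contracted vector. Applying $a^n$ to this coupling and letting $n\to\infty$ gives $m'_1=m'_2$. So $m'$ is invariant under $(\hat y,\dd)\mapsto(\dd\hat y,\dd)$. The restriction of $m$ to $\widehat Y\times\cN_k'$ therefore projects to a drift measure. This completes the proof of Proposition \ref{prop.drift}.

\subsection{From drift to a larger homogeneous measure}
We use Ratner's theorem in the following form \cite[Theorems 1 and 1.1]{Ra}. Let $\Lambda'$ be a discrete subgroup of a Lie group $G'$. Every probability measure on $G'/\Lambda'$ that is invariant and ergodic under an $\Ad$-unipotent one-parameter subgroup is a translate of the invariant probability measure on a closed orbit $L'\Lambda'/\Lambda'$, with $L'$ closed and connected. Only countably many groups $L'$ occur in this way.

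\begin{proof}[Proof of Proposition \ref{prop.step}]
Case 1 has been treated, so Proposition \ref{prop.drift} applies.

\textbf{An invariant flow.} Let $\mathcal T$ be the space of pairs $(y,v)$, where $y\in Y_{\cC}$ and $v$ is a unit vector in $\mathfrak n_{z(y)}/\mathfrak m_{z(y)}$. It carries the flow $(y,v)\mapsto(\exp(tv)y,v)$. The group $H$ acts on it, by conjugating and renormalizing $v$.

Take drift measures $m_j$ for a shrinking sequence of neighbourhoods. Write their displacements as $(z,\exp v)$, with $0<\|v\|\leq1/j$. The measure $m_j$ is invariant under applying $\dd$ to $y$ a number of times that depends on $\dd$, and in particular $\lfloor t/\|v\|\rfloor$ times. The images of the $m_j$ under $(y,\dd)\mapsto(y,v/\|v\|)$ are tight. So they have a non-zero limit point $m$ on $\mathcal T$. It is invariant under the flow, and its first marginal is at most $\lambda$.

Every $(y,v)$ in the support of $m$ satisfies
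\begin{equation}\label{eq.trace}
\tr(\pi v)=0\quad\text{for every recurrent }\pi\in\End(E_{z(y)}).
\end{equation}
Indeed, $v=\lim v_j/\|v_j\|$, where $(z_j,\exp v_j)$ is balanced, $z_j\to z(y)$ and $v_j\to0$. Translating by elements of $H$ that tend to $1$, we may assume $z_j=z(y)$. Then
\[
1=F_\pi(1,\exp v_j)=1+\tr(\pi v_j)+O(\|v_j\|^2),
\]
which gives \eqref{eq.trace}. By the same translation argument, \eqref{eq.trace} defines a closed $H$-invariant subset of $\mathcal T$.

The $H$-translates of $m$ are also flow-invariant, since translation only changes the speed by a factor that is constant on each orbit. Replace $m$ by a normalized limit point of the Ces\`aro averages of $\mu^{*n}*m$, which are tight. It is now a stationary, flow-invariant probability measure satisfying \eqref{eq.trace}. By ergodicity, its first marginal is $\lambda$.

\textbf{The flow is unipotent.} Suppose that the invariant set on which $v$ is not nilpotent has positive measure. On this set, let $\vartheta$ be the eigenvalue of $v$ of largest modulus, with least argument in $[0,2\pi)$ in case of a tie. Let $\pi$ be its spectral projection. The map $(y,v)\mapsto\Xi(z(y),\pi)$ is equivariant, so it sends $m$ to a stationary measure on $V$. By Lemma \ref{lem.linear}(ii), $\pi$ is a.s.\ recurrent. But $\tr(\pi v)=\vartheta\dim\im\pi\neq0$, contradicting \eqref{eq.trace}. So $v$ is a.s.\ nilpotent. By \eqref{eq.nilp}, it does not lie in $\mathfrak l_z/\mathfrak m_z$.

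\textbf{The new presentation.} For $m$-a.e.\ $(y,v)$, the orbit $\exp(tv)y$ equidistributes to a measure $\sigma_{y,v}$ on the fibre of $y$, which is ergodic for this flow. The assignment is $H$-equivariant, and $\int\sigma_{y,v}\,dm=\lambda$. Apply Ratner's theorem in $(N/L)/(R/L)$. It shows that $\sigma_{y,v}$ is a $G$-translate of one of countably many measures $\sigma'$. Each $\sigma'$ is the invariant probability measure on an orbit $L'R/R$, where $L'$ is closed and connected and $L\subsetneq L'\subseteq N$. Moreover $\sigma'$ is ergodic under a unipotent one-parameter subgroup of $L'$.

The measure $\nu_0'=\int g\nu_0\,d\sigma'(gR)$ is an $L'$-invariant probability measure on $L'\Lambda/\Lambda$. It is a Ratner measure. Indeed, a function invariant under the unipotent one-parameter subgroups of $L'$ is $M$-invariant. It is therefore constant on almost every translate $g\nu_0$ with $g\in L'$, and then constant by the ergodicity of $\sigma'$.

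The law of $\int g\nu_0\,d\sigma_{y,v}(gR)$ under $m$ is a stationary measure on the space of probability measures on $X$. Its barycentre is $\nu$, and it is carried by the countably many orbits $G\nu_0'$. A typical ergodic component is carried by one such orbit. It still has barycentre $\nu$, because $\nu$ is ergodic. This is a presentation of $\nu$ with $\dim L'>\dim L$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm.main}]
The pair $(\delta_\Lambda,\nu)$ is a presentation of $\nu$, so there is one with $\dim L$ maximal. Property (1) was proved in \S\ref{sub.disp}, and (2) follows from Proposition \ref{prop.step}. For (3), let $\phi\in C_c(Y)$. The Borel function
\[
y\mapsto\limsup_{n\to\infty}\frac1n\sum_{i<n}\int\phi(gy)\,d\mu^{*i}(g)
\]
takes equal values at synchronized points, so its sublevel sets are saturated. By the ergodic theorem, it has the same integral as $\phi$ against every stationary probability measure. This proves (3).
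\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.dich}]
If (1) fails, the presentation $(\delta_\Lambda,\nu)$ is maximal. Then $Y=X$, the base $Z$ is a point and $M$ is trivial. Two points are synchronized exactly when they lie in the same $U_\mu$-orbit. So Theorem \ref{thm.main} gives (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.stiff}]
We may assume that $\nu$ is ergodic, and apply Theorem \ref{thm.main}. It suffices to show that synchronized points of $Y_{\cC}$ are equal, for then every Borel subset of $Y_{\cC}$ is saturated.

For $z=gN$, put $\mathsf v_z=\pm\Ad(g)\mathsf v$. With a uniform random sign, $\mathsf v_{z(y)}$ has a stationary law. By Lemma \ref{lem.linear} and the hypothesis, $H$ acts through a compact group on the span of the vectors $\mathsf v_z$, $z\in\cC$. In particular $\cC$ is compact.

Let $y,wy\in Y_{\cC}$ be synchronized, with $w$ as in Definition \ref{def.sync}, and put $z=z(y)$. Choose $e_n\in a^nwM_z(a^n)^{-1}$ tending to $1$ in probability. Then $a^n(w\mathsf v_z-\mathsf v_z)=(e_n-1)a^n\mathsf v_z\to0$, so $w\in N_z$. The map $w|_{E_z}$ is conjugate to the restriction of $e_n$ to $E_{a^nz}$, so it is unipotent. Let $v\in\mathfrak n_z/\mathfrak m_z$ be its logarithm. Since $a^nv(a^n)^{-1}\to0$ in probability, the vector $v\wedge\mathsf v_z$ is contracted, hence zero. By \eqref{eq.nilp}, $v=0$. So $e_n\in\overline M_{a^nz}$. Elements of this group that are close to $1$ lie in $M_{a^nz}$. Therefore $w\in M_z$ and $wy=y$.
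\end{proof}

\end{document}
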